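\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Null Webs and Observability]{Null Webs and the Observability of Wave Equations with Time-Dependent Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a geometric criterion for a region to observe all wave equations with bounded time-dependent lower-order coefficients on a moving domain.
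It is the geometric control condition with rays replaced by \emph{null webs}, a class of sets that includes branching rays, and it contains and sharpens a theorem of Shao.
We prove that the criterion is also \emph{necessary}, already for smooth real potentials, in several settings, including all fixed domains with positively curved boundary.
In particular, the optimal time for observing a convex domain from its whole boundary is twice its circumradius, and not its diameter.
On an arbitrary fixed domain, we characterize the interior regions that observe in large time by the existence of a convex function.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the regions from which one can observe \emph{every} wave equation
\begin{equation}
\label{eq.wave} \Box \phi + \nabla_{\mc{X}} \phi + V \phi = 0 \text{ in } \U, \qquad \phi |_{\partial \U} = 0, \qquad \Box := -\partial_t^2 + \Delta_x,
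\end{equation}
where the domain $\U \subseteq \R^{1+n}$ and the coefficients $\mc{X}, V$ may depend on time.
We obtain:
\begin{enumerate}
\item[(I)] A \emph{sufficient} geometric condition, valid on every domain with timelike moving boundary.
\item[(II)] A \emph{converse}, when the unobserved part of the boundary is fixed and convex, and also for time-independent regions in arbitrary fixed domains.
\item[(III)] The \emph{optimal observation time} for the whole boundary of a convex domain.
\end{enumerate}

\subsection{Background}

As in \cite{Shao}, $\U$ is always a \emph{generalized timelike cylinder}.
This is an open set with smooth timelike boundary and nonempty bounded slices $\Omega_\tau = \{ x \mid (\tau, x) \in \U \}$, whose closure carries a smooth future timelike vector field tangent to $\partial \U$.
We write $g$ for the Minkowski metric and $\N$ for the outward $g$-unit normal.
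For $I = [\tau_-, \tau_+]$, we let $\M_I := \bar\U \cap \{ t \in I \}$ be the corresponding compact slab.
Its \emph{ends} are the slices $t = \tau_\pm$.

\subsubsection{Positive Results}

When neither the domain nor the coefficients depend on time, observability is essentially equivalent to the geometric control condition (GCC), which asks that every ray meet the observation region \cite{BLR, BG, LLTT}.
The proof needs a unique continuation theorem that is unavailable for general time-dependent coefficients.

For such coefficients one uses Carleman estimates.
These require a pseudoconvex weight \cite{Tataru}, which is usually built from a convex function of $x$ \cite{DZZ, LTY}.
The resulting conditions are stronger than the GCC; see \cite{Miller}.
On moving domains, the basic result is due to Shao.
Given $P = (t_0, x_0)$, let
\[
f_P := \tfrac14 [ |x - x_0|^2 - (t - t_0)^2 ], \qquad R_\pm (x_0) := \sup_{y \in \Omega_{\tau_\pm}} |y - x_0|,
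\]
and suppose that
\begin{equation}
\label{eq.shao} \tau_+ - t_0 > R_+ (x_0), \qquad t_0 - \tau_- > R_- (x_0).
\end{equation}
Then \cite[Theorem 1.6]{Shao} gives observability from every neighborhood of the closure of
\[
\Gamma_\dagger := \partial \U \cap \{ \tau_- < t < \tau_+, \ f_P > 0, \ \N f_P > 0 \}.
\]
This approach was extended to interior observation in \cite{Jena} and to curved backgrounds in \cite{JS}.

\subsubsection{Negative Results}

Without pseudoconvexity, local unique continuation can fail for smooth complex potentials \cite{AB, GS}.
Recently, Liao, L\"u, and Zhang \cite{LLZ} constructed particular fixed domains and interior regions that satisfy the GCC, but for which observability fails in every time for a smooth real potential.
They also found new observing regions in the disk.
They list as open the characterization of the regions that observe for all bounded time-dependent potentials.
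The papers \cite{Shao} and \cite{LLZ} are the closest to the present one.

\subsection{The Main Results}

An \emph{observation pair} $(\Gamma, \W)$ over $I$ consists of relatively open sets $\Gamma \subseteq \partial \U$ and $\W \subseteq \bar\U$, both contained in $\{ \tau_- < t < \tau_+ \}$.
Either may be empty.
Null vectors are nonzero by convention.

\begin{definition} \label{def.web}
Let $K \subseteq \M_I$ be compact and meet every slice of $\M_I$.
We call $K$ a \emph{null web} over $I$ if, whenever $\psi$ is smooth and $\psi |_K$ has a local maximum at a point $p$ with $\tau_- < t(p) < \tau_+$, at least one of the following holds:
\begin{itemize}
\item[(W1)] There is a null vector $L$ such that $L \psi = 0$ and $\nabla^2 \psi (L, L) \leq 0$ at $p$.
\item[(W2)] $p \in \partial \U$ and $\N \psi (p) \geq 0$.
\end{itemize}
The web is \emph{hidden} from $(\Gamma, \W)$ if $K \cap \W = \emptyset$ and (W1) always holds when $p \in \Gamma$.
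\end{definition}

\begin{example} \label{ex.graph}
Let $K \subseteq \M_I$ be a finite union of null segments that meets every slice.
Suppose that at each $p \in K$ outside the ends, some of the directions $L_i$ (future or past) in which $K$ leaves $p$ satisfy, with weights $\alpha_i > 0$,
\[
\textstyle \sum_i \alpha_i L_i = 0, \qquad \text{or} \qquad p \in \partial \U \text{ and } \sum_i \alpha_i L_i = -\N.
\]
Then $K$ is a null web.
Indeed, $L_i \psi \leq 0$ at a local maximum.
The first relation forces $L_i \psi = 0$, and hence (W1).
The second gives (W2).
Thus every reflected ray is a web, but so is a star of null segments whose directions balance at the center.
\end{example}

A hidden web may touch $\Gamma$ but may not use it as a mirror.
This corresponds to the exclusion of diffractive points in \cite{BLR}.

\subsubsection{Observability Estimates}

\begin{theorem} \label{thm.obs}
Let $n \geq 1$, and suppose no null web over $I$ is hidden from $(\Gamma, \W)$.
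Then there is $C > 0$ such that for all bounded $\mc{X}, V$ and all solutions $\phi \in C^2 (\M_I)$ of \eqref{eq.wave},
\begin{equation}
\label{eq.obs} \int_{\U \cap \{ t = \tau_\pm \}} ( |\nabla_{t,x} \phi|^2 + \phi^2 ) \leq e^{C ( 1 + \| \mc{X} \|_\infty^2 + \| V \|_\infty^{2/3} )} \left[ \int_\Gamma |\N \phi|^2 + \int_\W ( |\nabla_{t,x} \phi|^2 + \phi^2 ) \right].
\end{equation}
\end{theorem}

We say that $(\Gamma, \W)$ \emph{observes} if this conclusion holds.
For smooth coefficients and $\W = \emptyset$, exact controllability from $\Gamma$ then follows as in \cite[Section 5.2]{Shao}.

\begin{corollary} \label{cor.shao}
Assume \eqref{eq.shao}.
Every neighborhood of $\bar\Gamma_\dagger$ in $\partial \U$ observes.
If $P \notin \bar\U$, then so does $\Gamma_\dagger$ itself, and even an open set whose closure is a compact subset of $\Gamma_\dagger$.
\end{corollary}

\subsubsection{The Converse}

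Call $p \in \partial \U$ a \emph{fixed convex point} if $\U$ coincides near $p$ with $\R \times \Omega$ for some convex $\Omega$.
Our central result is that webs carry waves.

\begin{theorem} \label{thm.wave}
Let $n \geq 2$, let $K$ be a null web over $I$, and assume one of the following:
\begin{itemize}
\item[(A)] Every point of $K \cap \partial \U$ is a fixed convex point. (This set may be empty.)
\item[(B)] $\U = \R \times \Omega$, with $\Omega$ not necessarily convex, and $K = I \times K_0$.
\end{itemize}
Then, for any neighborhood $\mc{O}$ of $K$ and any compact interval $I'$ in the interior of $I$, there are real-valued $V, \phi \in C^\infty (\M_{I'})$ such that
\begin{equation}
\label{eq.invisible} \Box \phi + V \phi = 0, \qquad \phi |_{\partial \U} = 0, \qquad \emptyset \neq \supp \phi \subseteq \mc{O}.
\end{equation}
\end{theorem}

We say that $(\Gamma, \W)$ \emph{detects} if, for $\mc{X} = 0$ and every smooth real $V$, the only smooth solution of \eqref{eq.wave} on $\M_I$ with $\N \phi |_\Gamma = 0$ and $\phi |_\W = 0$ is zero.
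A pair that observes also detects.
We call $\partial \U$ \emph{strictly null convex} at a point if there $\nabla^2 \rho (L, L) < 0$ for all null $L$ tangent to $\partial \U$, where $\rho$ is a boundary defining function that is positive in $\U$.

\begin{theorem} \label{thm.iff}
Let $n \geq 2$, and let $I_0$ be a compact interval in the interior of $I$.
Let $\Lambda \subseteq \partial \U \cap \M_{I_0}$ and $\Lambda' \subseteq \M_{I_0}$ be compact.
Assume that $\partial \U$ is strictly null convex on $\Lambda$, and that all points of $\partial \U \cap \M_{I_0}$ outside $\Lambda \cup \Lambda'$ are fixed convex points.
The following are equivalent:
\begin{enumerate}
\item Every null web over $I$ meets $\Lambda \cup \Lambda'$.
\item Every observation pair over $I$ with $\Gamma \supseteq \Lambda$ and $\W \supseteq \Lambda'$ observes.
\item Every such pair detects.
\end{enumerate}
\end{theorem}

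If $\U = \R \times \Omega$, with $\partial \Omega$ having positive definite second fundamental form, then the hypotheses hold for \emph{all} $\Lambda, \Lambda'$, however these depend on time.
For time-independent regions and large times, the unobserved boundary need not be convex.

\begin{theorem} \label{thm.static}
Let $n \geq 2$ and $\U = \R \times \Omega$, with $\Omega$ smooth and bounded.
Let $\Lambda \subseteq \partial \Omega$ and $\Lambda' \subseteq \bar\Omega$ be compact, and assume the second fundamental form of $\partial \Omega$ is positive definite on $\Lambda$ (which may be empty).
Let $\Gamma_0 \subseteq \partial \Omega$ and $\W_0 \subseteq \bar\Omega$ range over open neighborhoods of $\Lambda$ and $\Lambda'$.
The following are equivalent:
\begin{enumerate}
\item For all $\Gamma_0, \W_0$, there is $\psi_0 \in C^\infty (\bar\Omega)$ with positive definite Hessian on $\bar\Omega \setminus \W_0$ and with $\N \psi_0 < 0$ on $\partial \Omega \setminus \Gamma_0$.
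\item For all $\Gamma_0, \W_0$, the pair $( (-T, T) \times \Gamma_0, (-T, T) \times \W_0 )$ observes for some $T$.
\item For all $\Gamma_0, \W_0$, this pair detects for some $T$.
\end{enumerate}
If $\Omega$ is a ball and $\Lambda' = \emptyset$, then these hold if and only if $\Lambda$ contains a closed hemisphere.
\end{theorem}

With $\Lambda = \emptyset$, this gives the characterization asked for in \cite{LLZ} on every smooth bounded domain, up to passing to neighborhoods.
We note that our estimate is in the energy space, whereas \cite{LLZ} works in $L^2 \times H^{-1}$.
Finally, the timespan required by \eqref{eq.shao} is sharp for convex slabs.

\begin{corollary} \label{cor.time}
Let $n \geq 2$, suppose $\U \cap \{ t \in I \}$ is convex, and let $T_\ast := \min_{\R^n} (R_+ + R_-)$.
\begin{itemize}
\item If $\tau_+ - \tau_- > T_\ast$, then the whole lateral boundary observes.
\item If $\tau_+ - \tau_- < T_\ast$, then for some smooth real $V$, a nonzero smooth solution of $\Box \phi + V \phi = 0$ on $\M_I$ vanishes near the whole lateral boundary.
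\end{itemize}
\end{corollary}

For a fixed convex domain, $T_\ast$ is twice the circumradius, which is the time given by the multiplier method \cite{Lions}.
For positively curved boundaries, the GCC holds in every time greater than the diameter.
The ratio of these times tends to $\sqrt{2n / (n+1)}$ as the domain approaches a regular simplex.

\begin{remark}
We do not prove the converse in complete generality.
We do not know whether Theorem \ref{thm.wave} holds for webs that reflect off a moving boundary, or for time-dependent webs that reflect off a nonconvex one.
Assumptions (A) and (B) enter only through Proposition \ref{prop.gap}.
We also do not decide borderline cases, such as $\tau_+ - \tau_- = T_\ast$.
\end{remark}

\subsubsection{Ideas of the Proofs}

That a suitable weight yields observability is classical \cite{Tataru}.
The point of Theorem \ref{thm.obs} is that webs are the only obstruction to finding a weight.
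This is an analogue of Rossi's local maximum principle \cite{Rossi}.
Critical points of the weight are handled by using two weights, an idea of Burq \cite{Burq}.

Theorem \ref{thm.wave} has two steps.
First, we replace the web, which may be very irregular, by finitely many tubes of rays that terminate inside one another.
The model is Tartar's four-point configuration in rank-one convexity (see \cite{Sz}).
The tool is a comparison argument from the theory of viscosity solutions \cite{CIL}, in the spirit of \cite{BB}.

Second, we fill the tubes with waves of increasing frequency and decreasing amplitude, as in the local constructions \cite{AB, GS}.
We control the interference between tubes by choosing the waves at random.
The errors are then converted into a real potential by an algebraic device in the manner of \cite[Section 2.3.8]{Gromov}.
A correction of this kind, with a sum of squares as denominator, is used in \cite{LLZ}.

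\subsection{Outline of the Paper}

\begin{itemize}
\item Section \ref{sec.prelim} relates webs to weights.
\item Section \ref{sec.carleman} proves the Carleman estimate and Theorem \ref{thm.obs}.
\item Sections \ref{sec.beams} and \ref{sec.waves} carry out the two steps of Theorem \ref{thm.wave}.
\item Section \ref{sec.app} derives the remaining results.
\end{itemize}

\section{Preliminaries} \label{sec.prelim}

\subsection{The Geometric Setting}

Norms, dot products, and distances are Euclidean, while $\nabla^\sharp$ is the $g$-gradient.
We fix a smooth defining function $\rho$ on $\R^{1+n}$, positive in $\U$, such that
\begin{equation}
\label{eq.rho} \rho = 0, \qquad \nabla^\sharp \rho = -\N, \qquad \Box \rho = 0 \qquad \text{on } \partial \U.
\end{equation}
The last condition is achieved by replacing $\rho$ with $\rho e^{a \rho}$ for a suitable function $a$.
A function $\psi$ is \emph{null convex} at a point if there $\nabla^2 \psi (L, L) \geq 0$ for all null $L$.
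It is \emph{strictly null convex} if the inequality is strict.

\begin{lemma} \label{lem.h}
For any $I$, there is a smooth $h$, strictly null convex on $\M_I$, with $\N h = -1$ on $\partial \U$.
\end{lemma}

\begin{proof}
Let $a$ be a smooth extension of $\N t$, and let $\tilde t := t + \varepsilon a \arctan (\rho / \varepsilon)$.
Then $\N \tilde t = 0$.
Moreover, $d \tilde t = dt + \vartheta a \, d\rho + O(\varepsilon)$ on $\M_I$, where $\vartheta := (1 + \rho^2 / \varepsilon^2)^{-1}$.
Since $\vartheta \rho \leq \varepsilon$, \eqref{eq.rho} gives
\[
g ( \nabla^\sharp \tilde t, \nabla^\sharp \tilde t ) = -1 - (2 \vartheta - \vartheta^2) a^2 + O(\varepsilon) < 0
\]
for small $\varepsilon$.
Hence $L \tilde t \neq 0$ for all null $L$.
Add a constant so that $\tilde t \geq 0$ on $\M_I$, and take $h := \rho + e^{\mu \tilde t}$ with $\mu$ large.
\end{proof}

\subsection{Linear Wave Equations}

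For a solution of \eqref{eq.wave} on $\M_I$, let
\[
E(\tau) := \int_{\U \cap \{ t = \tau \}} [ |\nabla_{t,x} \phi|^2 + (1 + \| V \|_\infty) \phi^2 ].
\]
The energy estimate of \cite[Section 2.2]{Shao}, which uses only the boundedness of $\mc{X}$ and $V$, states that
\begin{equation}
\label{eq.energy} E(\tau) \leq e^{C ( 1 + \| \mc{X} \|_\infty + \| V \|_\infty^{1/2} )} E(\tau'), \qquad \tau, \tau' \in I.
\end{equation}

We also use the smooth theory of the Dirichlet problem \cite[Section 24.1]{Hor}.
For smooth coefficients, Cauchy data in $C^\infty_c (\Omega_\tau)$ give smooth solutions.
A smooth source supported in a fixed slab gives a smooth solution that vanishes in the past.
On each slab, every $C^j$-norm of this solution is bounded by some $C^{j'}$-norm of the source.

\subsection{Webs and Weights}

\begin{definition}
A \emph{weight} for $(\Gamma, \W)$ is a function $\psi \in C^\infty (\M_I)$ such that:
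\begin{itemize}
\item $\psi$ is strictly null convex on $\M_I \setminus \W$.
\item $\N \psi < 0$ on $(\partial \U \cap \M_I) \setminus \Gamma$.
\item $\psi < 0$ on the ends of $\M_I$, and $\psi > 0$ on some slice.
\end{itemize}
\end{definition}

\begin{lemma} \label{lem.hull}
Let $J \subseteq \R$ be an open interval, possibly unbounded.
Let $\Gamma \subseteq \partial \U$ and $\W \subseteq \bar\U$ be relatively open and contained in $\{ t \in J \}$.
Let $\mc{P}$ be the cone of nonnegative $\psi \in C^\infty_c ( \bar\U \cap \{ t \in J \} )$ that are null convex outside $\W$ and satisfy $\N \psi \leq 0$ on $\partial \U \setminus \Gamma$.
Then the common zero set $K \subseteq \bar\U$ of $\mc{P}$ misses $\W$.
Moreover, at points $p$ with $t(p) \in J$, it satisfies the alternative of Definition \ref{def.web}, with (W1) holding if $p \in \Gamma$.
\end{lemma}

\begin{proof}
Bump functions supported in $\W$ with $\N \psi = 0$ belong to $\mc{P}$, so $K \cap \W = \emptyset$.

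Suppose the second claim fails for a test function $\psi_0$ at $p$, with $\psi_0 (p) = 0$.
For large $\mu$ and a small closed ball $B \subseteq \{ t \in J \}$ about $p$, the function $\psi_1 := e^{\mu \psi_0} - 1 - | \cdot - p |^4$ is strictly null convex on $B$.
It also satisfies $\N \psi_1 < 0$ on $(B \cap \partial \U) \setminus \Gamma$ and is negative on $K \cap \partial B$.
For small $\varepsilon > 0$, the compact set $\bar\U \cap \partial B \cap \{ \psi_1 \geq -\varepsilon \}$ misses $K$.
Hence there is $\psi_2 \in \mc{P}$ with $\psi_2 > \psi_1 + \varepsilon$ on $\bar\U \cap \partial B$.

Let $F$ be smooth and convex, with $0 \leq F' \leq 1$, vanishing exactly on $(-\infty, 0]$.
Define
\[
\psi := \psi_2 + F ( \psi_1 + \varepsilon - \psi_2 ) \text{ in } B, \qquad \psi := \psi_2 \text{ outside } B.
\]
This is smooth.
In $B$, we have $d\psi = (1 - F') d\psi_2 + F' d\psi_1$ and $\nabla^2 \psi \geq (1 - F') \nabla^2 \psi_2 + F' \nabla^2 \psi_1$.
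Thus $\psi \in \mc{P}$.
But $\psi(p) = F(\varepsilon) > 0$, contradicting $p \in K$.
\end{proof}

\begin{proposition} \label{prop.weight}
$(\Gamma, \W)$ has a weight if and only if no null web is hidden from it.
\end{proposition}

\begin{proof}
The maximum of a weight on a hidden web would be positive.
It would thus be attained outside the ends, violating Definition \ref{def.web}.

Conversely, apply Lemma \ref{lem.hull} with $J = (\tau_-, \tau_+)$.
If there is no hidden web, then $K$ misses some slice, so some $\psi \in \mc{P}$ is positive on that slice.
Then $\psi + \varepsilon ( h - \max_{\M_I} h - 1 )$ is a weight for small $\varepsilon > 0$.
\end{proof}

\section{Carleman and Observability Estimates} \label{sec.carleman}

We abbreviate $e_\lambda [u] := \lambda |\nabla_{t,x} u|^2 + \lambda^3 u^2$.

\begin{theorem} \label{thm.carleman}
Suppose $(\Gamma, \W)$ has a weight.
Then there is $\Psi \in C(\M_I)$, with $\Psi < 1$ on the ends and $\Psi > 1$ on some slice, such that
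\begin{equation}
\label{eq.carleman} \int_{\M_I} e^{2 \lambda \Psi} e_\lambda [u] \lesssim \int_{\M_I} e^{2 \lambda \Psi} |\Box u|^2 + \lambda \int_\Gamma e^{2 \lambda \Psi} |\N u|^2 + \int_\W e^{2 \lambda \Psi} e_\lambda [u]
\end{equation}
for all large $\lambda$ and all $u \in C^2 (\M_I)$ that vanish on $\partial \U$ and near the ends.
\end{theorem}

\subsection{Proof of Theorem \ref{thm.carleman}}

\subsubsection{A Pair of Weights}

Let $\psi_1$ be a weight, extended smoothly to $\R^{1+n}$.
Fix a null vector $L$, and let $\psi_2 := \psi_1 (\cdot + \varepsilon L)$.
For small $\varepsilon > 0$ this is also a weight, and $\psi_1$ is strictly convex on the segment $[p, p + \varepsilon L]$ for each $p \in \M_I \setminus \W$.
Hence $\psi_i < \psi_{3-i}$ at each critical point of $\psi_i$ in $\M_I \setminus \W$.
By compactness, there is $\delta > 0$ such that
\[
d\psi_i \neq 0 \text{ on } \M_I \setminus (\W \cup \mc{O}_i), \qquad \mc{O}_i := \M_I \cap \{ \psi_i < \psi_{3-i} - \delta \}.
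\]

Fix $i$ and write $\psi = \psi_i$.
By Finsler's lemma \cite{Finsler}, a quadratic form that is positive on null vectors becomes positive definite after subtracting a suitable multiple of $g$.
A partition of unity then yields a smooth $b$ such that $B := \nabla^2 \psi - b g$ is positive definite on $\M_I \setminus \W$.
Put $\varphi := e^{\mu \psi}$, $\beta := \mu \varphi b$, and $q := g ( \nabla^\sharp \psi, \nabla^\sharp \psi )$.
Then
\begin{align}
\label{eq.pos1} \nabla^2 \varphi - \beta g &= \mu \varphi ( B + \mu \, d\psi \otimes d\psi ), \\
\label{eq.pos2} ( \nabla^2 \varphi + \beta g ) ( \nabla^\sharp \varphi, \nabla^\sharp \varphi ) &= \mu^3 \varphi^3 [ B ( \nabla^\sharp \psi, \nabla^\sharp \psi ) + 2 b q + \mu q^2 ].
\end{align}
The form \eqref{eq.pos1} is positive definite outside $\W$.
Since $2 b q + \mu q^2 \geq -b^2 / \mu$, we can fix $\mu$, the same for both $i$, so that \eqref{eq.pos2} is positive outside $\W \cup \mc{O}_i$.

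\subsubsection{The Integral Estimate}

Let $v := e^{\lambda \varphi} u$ and $a := \frac12 \Box \varphi - \beta$.
Then $e^{\lambda \varphi} \Box u = P_1 v + P_2 v - 2 \lambda \beta v$, where
\[
P_1 v := \Box v + \lambda^2 g ( \nabla^\sharp \varphi, \nabla^\sharp \varphi ) v, \qquad P_2 v := -2 \lambda [ g ( \nabla^\sharp \varphi, \nabla^\sharp v ) + a v ].
\]
Integrating by parts and using $v |_{\partial \U} = 0$, we obtain
\begin{align*}
\int P_1 v \, P_2 v &= 2 \lambda \int ( \nabla^2 \varphi - \beta g ) ( \nabla^\sharp v, \nabla^\sharp v ) + 2 \lambda^3 \int ( \nabla^2 \varphi + \beta g ) ( \nabla^\sharp \varphi, \nabla^\sharp \varphi ) v^2 \\
&\qquad - \lambda \int (\Box a) v^2 - \lambda \int_{\partial \U} \N \varphi \, |\N v|^2.
\end{align*}
The left side is at most $C \int ( e^{2 \lambda \varphi} |\Box u|^2 + \lambda^2 v^2 )$, and $\N \varphi < 0$ outside $\Gamma$.
Also, $e_\lambda [v] \simeq e^{2 \lambda \varphi} e_\lambda [u]$.
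For large $\lambda$, this gives \eqref{eq.carleman} with $\Psi$ replaced by $\varphi_i = e^{\mu \psi_i}$ and with $\W$ replaced by $\W \cup \mc{O}_i$.

We add the two estimates.
On $\mc{O}_i$ we have $\varphi_i \leq \varphi_{3-i} - c$ for some $c > 0$, so the integrals over $\mc{O}_i$ are absorbed into the left side.
This proves \eqref{eq.carleman} with $\Psi := \max (\varphi_1, \varphi_2)$. \qed

\subsection{Proof of Theorem \ref{thm.obs}}

By Proposition \ref{prop.weight}, Theorem \ref{thm.carleman} applies.
Take $u = \chi(t) \phi$, where $\chi$ vanishes near $\tau_\pm$ and equals $1$ on every slice on which $\Psi \geq 1$ somewhere.
Let $\lambda_\ast := 1 + \| \mc{X} \|_\infty^2 + \| V \|_\infty^{2/3}$.
When $\lambda / \lambda_\ast$ is large, the terms $\nabla_{\mc{X}} u$ and $V u$ in $\Box u$ are absorbed into the left side of \eqref{eq.carleman}.
The terms containing derivatives of $\chi$ are supported where $\Psi \leq 1$, whereas $\Psi \geq 1 + c$ on a slab of positive height.
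By \eqref{eq.energy},
\[
e^{2 \lambda (1 + c) - C \lambda_\ast} E(\tau_\pm) \leq e^{2 \lambda + C \lambda_\ast} E(\tau_\pm) + e^{C \lambda} \left[ \int_\Gamma |\N \phi|^2 + \int_\W ( |\nabla_{t,x} \phi|^2 + \phi^2 ) \right].
\]
Taking $\lambda$ to be a large fixed multiple of $\lambda_\ast$ yields \eqref{eq.obs}. \qed

\section{From Webs to Beams} \label{sec.beams}

In this section and the next, $n \geq 2$.

\subsection{Beam Networks}

\begin{definition}
A \emph{beam} consists of a number $s_0 \in (0, 1)$ and a continuous map
\[
\kappa: [-1, 1] \times \{ y \in \R^n \mid |y| \leq 1 \} \to \bar\U
\]
of one of the following two types:
\begin{itemize}
\item \emph{Straight}: $\kappa$ is a smooth embedding into $\U$. It has one \emph{branch}, namely $\kappa$ itself.
\item \emph{Reflected}: the restrictions of $\kappa$ to $s \geq 0$ and to $s \leq 0$, called its \emph{branches}, are smooth embeddings.
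The curves $s \mapsto \kappa(s, y)$ meet $\partial \U$ exactly at $s = 0$, and transversally.
\end{itemize}
Each branch carries a smooth \emph{phase} $\theta$ such that $\nabla^\sharp \theta$ is null and parallel to $\partial_s \kappa$, and $\partial_s \kappa$ is future-directed.
The two phases of a reflected beam agree at $s = 0$.
The \emph{core} and the \emph{caps} of the beam are
\[
\kappa ( \{ |s| < s_0, \ |y| < 1 \} ), \qquad \kappa ( \{ s_0 \leq |s| \leq 1, \ |y| \leq 1 \} ).
\]
A \emph{network} over $I'$ is a finite family of beams such that the union of the cores meets $\M_{I'}$ and contains every point of $\M_{I'}$ that lies in a cap.
\end{definition}

Cores are relatively open in $\bar\U$, and caps are compact subsets of $\U$.

\begin{lemma} \label{lem.beams}
Consider one of the following:
\begin{itemize}
\item A null segment in $\U$ with midpoint $q$.
\item The two segments from $q \in \partial \U$ to $q + \ell (\pm Z - \N)$, where $Z$ is a future unit timelike vector tangent to $\partial \U$ at $q$, and $\ell > 0$ is small.
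\end{itemize}
Then there are beams arbitrarily close to this curve whose core contains $q$ and whose caps are arbitrarily close to its two endpoints.
\end{lemma}

\begin{proof}
In the first case, take a linear phase and a thin tube of parallel segments.
In the second, take a function on $\partial \U$ with gradient $Z$ at $q$.
The eikonal equation with this boundary value has two noncharacteristic local solutions, with gradients $Z \mp \N$ at $q$.
Their gradient lines are straight, and we take those issuing from a small disk in $\partial \U$ about $q$.
In both cases, choose $s_0$ close to $1$.
\end{proof}

\begin{theorem} \label{thm.network}
Under the hypotheses of Theorem \ref{thm.wave}, there is a network over $I'$ contained in $\mc{O}$.
\end{theorem}

To prove this, we may assume $\mc{O} = \{ x \in \bar\U \mid \dist (x, K) < \varepsilon \}$, where $\varepsilon$ is small and in particular less than $\dist (I', \partial I)$.
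Call a relatively open $Q \subseteq \mc{O}$ \emph{saturated} if it contains the core of each beam in $\mc{O}$ whose caps lie in $Q$.
The key fact is that saturated neighborhoods of $K$ cannot be thin.

\begin{proposition} \label{prop.gap}
There is $\varepsilon' \in (0, \varepsilon]$ such that $\dist (K, \bar\U \setminus Q) \geq \varepsilon'$ for every saturated $Q$ that contains $K \cup (\mc{O} \setminus \M_{I'})$.
\end{proposition}

\begin{proof}[Proof (Proposition \ref{prop.gap} $\Rightarrow$ Theorem \ref{thm.network})]
Let
\[
Q_0 := (\mc{O} \setminus \M_{I'}) \cup \{ x \in \bar\U \mid \dist (x, K) < \varepsilon' / 2 \}.
\]
Let $Q_{j+1}$ be the union of $Q_j$ and the cores of all beams in $\mc{O}$ with caps in $Q_j$.
Since caps are compact, $\bigcup_j Q_j$ is saturated.
Hence the compact set $K' := \{ x \in \bar\U \mid \dist (x, K) \leq \varepsilon' / 2 \}$ lies in some $Q_j$.

Each point of $Q_0$ lies in the core of a beam contained in $Q_0$, by Lemma \ref{lem.beams}.
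Thus, for $i \geq 1$, any compact subset of $Q_i$ is covered by finitely many cores of beams with caps in $Q_{i-1}$.
Cover $K'$ in this way, then cover the resulting caps, and continue.
After finitely many steps, the only caps not yet covered lie in $Q_0$.
Since $Q_0 \cap \M_{I'} \subseteq K'$, the beams we have chosen form a network.
\end{proof}

\subsection{The Contact Lemma}

Fix $Q$ as in Proposition \ref{prop.gap}, and let
\[
F := \{ x \in \bar\U \setminus Q \mid \dist (x, K) \leq \varepsilon \}.
\]
This set is compact and disjoint from $K$.
If $(p, q) \in K \times F$ and $|q - p| < \varepsilon$, then $q \in \mc{O} \cap \M_{I'}$.
In that case, $p$ is not on the ends of $\M_I$, and $F$ coincides with $\bar\U \setminus Q$ near $q$.

\begin{lemma} \label{lem.contact}
Let $\Phi$ be smooth near such a pair $(p, q)$ and have a local minimum on $K \times F$ there.
Let $\xi := -d_p \Phi$ and $\eta := d_q \Phi$, and let $A$ be the Hessian of $\Phi$ at $(p, q)$.
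Assume
\begin{equation}
\label{eq.signs} \xi(\N) < 0 \text{ if } p \in \partial \U, \qquad \eta(\N) > 0 \text{ if } q \in \partial \U.
\end{equation}
Then, for each $\alpha > 0$, there are a null vector $L = (1, \omega)$ with $\xi(L) = 0$ and a symmetric form $Y$ with $\| Y \| \leq \alpha^{-1} + \| A \| + \alpha \| A \|^2$ such that
\begin{equation}
\label{eq.Y1} Y(T, T) \leq (A + \alpha A^2) \big( (L, T), (L, T) \big), \qquad T \in \R^{1+n}.
\end{equation}
If $\eta$ is spacelike, then in addition
\begin{equation}
\label{eq.Y2} Y(L', L') \geq 0 \qquad \text{for all null } L' \text{ with } \eta(L') = 0.
\end{equation}
\end{lemma}

\begin{proof}
For a closed set $S$, call $(x, \ell, X)$ a \emph{jet of $S$} if $x \in S$ and
\[
\ell (x' - x) + \tfrac12 X (x' - x, x' - x) \geq -o ( |x' - x|^2 ) \qquad \text{as } x' \to x \text{ in } S.
\]
We apply \cite[Theorem 3.2]{CIL} to the zero functions on $K$ and $F$.
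It gives symmetric $X, Y$ such that $(p, -\xi, X)$ is a limit of jets $(p_j, -\xi_j, X_j)$ of $K$, $(q, \eta, Y)$ is a limit of jets $(q_j, \eta_j, Y_j)$ of $F$, and
\[
-( \alpha^{-1} + \| A \| ) \operatorname{Id} \leq \operatorname{diag} (X, Y) \leq A + \alpha A^2.
\]

The quadratic function with differential $\xi_j$ and Hessian $-X_j - j^{-1} \operatorname{Id}$ at $p_j$ has a local maximum on $K$ there.
For large $j$, \eqref{eq.signs} excludes (W2), so (W1) holds.
Along a subsequence, we obtain a null $L = (1, \omega)$ with $\xi(L) = 0$ and $X(L, L) \geq 0$.
This proves \eqref{eq.Y1}.

Now let $\eta$ be spacelike.
We first show $q \notin \partial \U$.
Otherwise, let $\eta^\top$ be the tangential part of $\eta$, so that $g(\eta^\top, \eta^\top) + \eta(\N)^2 > 0$.
The infimum of $|\eta(Z)|^2$ over unit timelike tangent vectors $Z$ is $\max ( 0, -g(\eta^\top, \eta^\top) )$.
Hence $|\eta(Z)| < \eta(\N)$ for some such $Z$, that is, $\eta(\pm Z - \N) < 0$.
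By minimality, $q + \ell (\pm Z - \N) \in Q$ for small $\ell > 0$.
Lemma \ref{lem.beams} and saturation give $q \in Q$, which is false.

Finally, suppose \eqref{eq.Y2} fails for some $L'$.
Since $\eta$ is spacelike, its kernel meets the null cone transversally.
So there are null $L'_j \to L'$ with $\eta_j (L'_j) = 0$, and $Y_j (L'_j, L'_j) < 0$ for large $j$.
Then $q_j \pm \ell L'_j \in Q$ for small $\ell > 0$.
Lemma \ref{lem.beams} gives $q_j \in Q$, which is again false.
\end{proof}

\subsection{Proof of Proposition \ref{prop.gap}}

We write $w = (w_0, w') := q - p$, and we split covectors into time and space parts in the same way.

\subsubsection{Case (A)}

If $\varepsilon$ is small, then at each $x \in \partial \U \cap \mc{O}$, the normal has no time component, and
\begin{equation}
\label{eq.convex} (x' - x) \cdot \N(x) \leq 0 \qquad \text{for } x' \in \bar\U, \ |x' - x| < \varepsilon.
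\end{equation}
We claim that $\varepsilon' = \varepsilon$ works.
Suppose instead that $\gamma := \dist (K, F) \in (0, \varepsilon)$.
Let $a$ be the value of $w_0$ for one pair realizing this distance, and choose $\sigma = \pm 1$ with $\sigma a = |a|$.
Put
\[
\Phi(p, q) := \tfrac12 |w|^2 + \tfrac12 (w_0 - a)^2 - \delta [ \varpi(p) + \rho(p) + \rho(q) ], \qquad \varpi := e^{\mu (\sigma t + t_1)},
\]
where $t_1$ is chosen so that $\varpi \geq 1$ on $\M_I$.
We will fix $\mu$ large and then let $\delta \searrow 0$.
Constants do not depend on $\mu$ unless indicated.

Let $(p, q)$ minimize $\Phi$ on $K \times F$, and abbreviate $\varpi = \varpi(p)$.
As $\delta \searrow 0$, we have $|w| \to \gamma$ and $w_0 \to a$.
Moreover,
\[
\xi = (2 w_0 - a, w') + \delta [ \sigma \mu \varpi \, dt + d\rho(p) ], \qquad \eta = (2 w_0 - a, w') - \delta \, d\rho(q).
\]
By \eqref{eq.convex} and $\N \rho = -1$, \eqref{eq.signs} holds.
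Apply Lemma \ref{lem.contact} with $\alpha = 1$.
For small $\delta$, we have $\| Y \| \leq C$.

We now construct a timelike vector in $\ker \eta$ close to $L$.
Since $\xi(L) = 0$,
\[
\sigma \eta(L) = -\delta [ \mu \varpi + O(1) ] \in [ -2 \delta \mu \varpi, 0 )
\]
for large $\mu$.
On the other hand, there is $z \in \R^n$ with $|z| \leq \frac12$ and
\[
\sigma \eta(1, z) = \sigma \eta_0 + \tfrac12 |\eta'| \geq \gamma / 4.
\]
The inequality holds for small $\delta$ because $\sigma \eta_0 \to |a|$ and $|\eta'| \to (\gamma^2 - a^2)^{1/2}$.
Thus there is $y$ on the segment from $\omega$ to $z$ such that $T := (1, y)$ satisfies
\begin{equation}
\label{eq.T} \eta(T) = 0, \qquad |y| < 1, \qquad |y - \omega| \leq C \delta \mu \varpi / \gamma.
\end{equation}
In particular, the nonzero covector $\eta$ annihilates a timelike vector, so it is spacelike.

The set $\{ v \in \R^n \mid |v| \leq 1, \ \eta(1, v) = 0 \}$ is a disk of dimension $n - 1 \geq 1$.
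The function
\[
v \mapsto Y \big( (1, v), (1, v) \big) + \| Y \| (1 - |v|^2)
\]
is concave, and it is nonnegative on the rim of this disk by \eqref{eq.Y2}.
It is therefore nonnegative at $y$, and \eqref{eq.T} gives
\[
Y(T, T) \geq -C \delta \mu \varpi / \gamma.
\]

The Hessian of the first two terms of $\Phi$ annihilates $(L, L)$, and $T - L = O_\mu (\delta)$.
Hence \eqref{eq.Y1} gives
\[
Y(T, T) \leq -\delta \mu^2 \varpi + C \delta + O_\mu (\delta^2).
\]
Dividing by $\delta \varpi$ and letting $\delta \searrow 0$, we obtain $\mu^2 \leq C \mu / \gamma + C$.
This is false for large $\mu$.

\subsubsection{Case (B)}

There is $C_0 > 0$ with $(x' - x) \cdot \N(x) \leq C_0 |x' - x|^2$ for $x \in \partial \U$ and $x' \in \bar\U$.
Let $\varpi := e^{4 C_0 h}$, with $h$ given by Lemma \ref{lem.h} on a slab containing $\bar{\mc{O}}$.
Then $\varpi$ is strictly null convex there, and $\N \varpi = -4 C_0 \varpi$.
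We may assume $F \neq \emptyset$.
Choose $\gamma > 0$ so that
\[
\Phi(p, q) := |w| - \gamma [ \varpi(p) + \varpi(q) ]
\]
has minimum $0$ on $K \times F$, attained at $(p, q)$.
Then $|w| \simeq \gamma \simeq \dist (K, F)$.
All constants here are independent of $Q$, so it suffices to derive a contradiction for small $\gamma$.

With $\hat w := w / |w|$, we have $\xi = \hat w + \gamma \, d\varpi(p)$ and $\eta = \hat w - \gamma \, d\varpi(q)$.
If $p \in \partial \U$, then
\[
\xi(\N) \leq C_0 \gamma [ \varpi(p) + \varpi(q) ] - 4 C_0 \gamma \varpi(p) < 0.
\]
The other half of \eqref{eq.signs} follows in the same way.
Apply Lemma \ref{lem.contact} with $\alpha = \gamma^5$, so that $\alpha A^2 = O(\gamma^3)$.

Since $K = I \times K_0$, we can move $p$ in time within $K$, so $\xi_0 = 0$.
Hence $\xi' \cdot \omega = 0$, and $\eta = \xi + O(\gamma)$ is spacelike.
There is $\beta = O(\gamma)$ such that the null vector
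\[
L' := ( 1, \ \omega \cos \beta + |\xi'|^{-1} \xi' \sin \beta )
\]
lies in $\ker \eta$.
Then $L' - L = \beta \hat w + O(\gamma^2)$.
The Hessian of $|w|$ annihilates $\hat w$ and has size $O(\gamma^{-1})$.
So \eqref{eq.Y1} and \eqref{eq.Y2} yield
\[
0 \leq Y(L', L') \leq -\gamma [ \nabla^2 \varpi |_p (L, L) + \nabla^2 \varpi |_q (L', L') ] + O(\gamma^3) \leq -c \gamma + O(\gamma^3),
\]
with $c > 0$.
This is false for small $\gamma$. \qed

\section{Invisible Waves} \label{sec.waves}

Theorem \ref{thm.wave} follows from Theorem \ref{thm.network} and the next result, which holds on every generalized timelike cylinder.

\begin{theorem} \label{thm.fill}
If $\mc{O}$ contains a network over $I'$, then \eqref{eq.invisible} holds for some real $V, \phi \in C^\infty (\M_{I'})$.
\end{theorem}

We work in a fixed slab that contains $\M_{I'}$ and the network in its interior.
Let $\mc{C}$ be the union of the caps.
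Let $G_k$ be the union, over all beams, of $\kappa ( \{ |s| < s_0, \ |y| < 1 - 1/k \} )$.

Throughout, $k$ is large, $\lambda_k := 2^k$, and $C$ denotes constants independent of $k$.
A sequence of smooth functions is \emph{moderate} if each of its $C^j$-norms is $O(\lambda_k^{C_j})$ for some $C_j$.
It is \emph{negligible} if each of its $C^j$-norms is $O(\lambda_k^{-B})$ for all $B$.
For functions vanishing on $\partial \U$, division by $\rho$ preserves both properties.

\subsection{Converting Errors into a Potential}

Let $m := n + 3$.
For a real function $w$ on a Lorentzian manifold, regard $H_w := \nabla^\sharp w$ as a derivation.
Define
\[
S(w) := \sum_{j = 0}^m ( H_w^j w )^2, \qquad \mc{S}(\phi) := S(\phi) + S(\phi / \rho),
\]
where $\phi$ is a smooth function vanishing on $\partial \U$.
If $w = \phi / \rho$, then
\begin{equation}
\label{eq.tangent} 2 H_w \rho = \Box \phi - \rho \Box w - w \Box \rho.
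\end{equation}
So if $\Box \phi$ also vanishes on $\partial \U$, then $H_w$ is tangent to $\partial \U$ by \eqref{eq.rho}.
In this case, $S(w) |_{\partial \U} = S(w |_{\partial \U})$, where the right side refers to the induced metric.

\begin{lemma} \label{lem.repair}
Let $\phi \in C^\infty (\M_{I'})$ satisfy $\phi = \Box \phi = 0$ on $\partial \U$.
Let $F \in \rho^3 C^\infty (\M_{I'})$, and suppose $\mc{S}(\phi) > 0$ on $\supp F$.
Then there are smooth $a, c$, supported in $\supp F$, such that
\begin{equation}
\label{eq.repair} F = a \phi - 2 H_\phi c.
\end{equation}
They are obtained by applying linear differential operators of fixed order to $F / (\rho^3 \mc{S}(\phi))$.
The coefficients of these operators are fixed polynomials in $\rho$, $\phi / \rho$, $\Box \rho / \rho$, $\Box \phi / \rho$, and their derivatives.
\end{lemma}

\begin{proof}
For any vector field $H$ and functions $b, w$,
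\begin{equation}
\label{eq.chain} b H^j w = H c' + (-1)^j (H^j b) w, \qquad c' := \sum_{i < j} (-1)^i (H^i b) (H^{j - 1 - i} w).
\end{equation}
With $w = \phi / \rho$, write
\[
F = \sum_j \frac{F H_\phi^j \phi}{\mc{S}(\phi)} \, H_\phi^j \phi + \rho \sum_j \frac{F H_w^j w}{\rho \, \mc{S}(\phi)} \, H_w^j w.
\]
By \eqref{eq.chain}, the first sum has the required form.
In the second, the coefficients $b$ lie in $\rho^2 C^\infty$.
Since $H_w$ is tangent to $\partial \U$, so do the resulting functions $c'$.
It remains to note that
\[
\rho H_w c' = H_\phi c' - \rho^{-1} g ( \nabla^\sharp \rho, \nabla^\sharp c' ) \, \phi,
\]
in which the coefficient of $\phi$ is smooth.
The last assertion follows from these formulas and \eqref{eq.tangent}.
\end{proof}

\subsection{A Genericity Lemma}

We obtain lower bounds for $S$ in two settings:
\begin{itemize}
\item On $\bar\U$, where $d := n + 1$, and $\mc{J}$ is the space of real polynomials of degree at most $m$ that are annihilated by $\Box$.
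\item On $\partial \U$, where $d := n$, and $\mc{J}$ is the space of all real polynomials of degree at most $m$, in the coordinates of a fixed finite atlas.
\end{itemize}
By the \emph{$m$-jet} of a function at a point, we mean its Taylor polynomial of degree $m$ centered there.

\begin{lemma} \label{lem.generic}
In either setting, let $w_k$ be moderate, and let $Y_k$ be any sets.
For each $x \in Y_k$, suppose we are given a fixed finite number of real functions, moderate uniformly in $x$, such that:
\begin{itemize}
\item Their $m$-jets at all points of $Y_k$ belong to $\mc{J}$.
\item Each $P \in \mc{J}$ is the $m$-jet at $x$ of a linear combination of them with coefficients $O(\lambda_k^C |P|)$.
\end{itemize}
Then, for each $B$, there are finite linear combinations $z_k$ of all these functions, whose coefficients have absolute sum at most $\lambda_k^{-B}$, such that $S(w_k + z_k) \geq \lambda_k^{-C'}$ on $Y_k$ for some constant $C'$.
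\end{lemma}

\begin{proof}
The spanning property at $x$ persists at points of $Y_k$ within distance $\lambda_k^{-C}$ of $x$.
So we can select $\lambda_k^C$ of the functions that together have this property at every point of $Y_k$.
Choose their coefficients independently and uniformly in $[-\lambda_k^{-B'}, \lambda_k^{-B'}]$.
Here $B'$ is so large that the required bound holds and $\| z_k \|_{C^{m+1}} \leq 1$.

For fixed $x$, the $m$-jet of $z_k$ is a bounded random element of $\mc{J}$ with density at most $\lambda_k^C$.
To see this, choose $\dim \mc{J}$ of the functions whose jets have determinant at least $\lambda_k^{-C}$ in absolute value, and condition on the other coefficients.
Write $w := w_k + z_k$ and $H := H_w$.
The quantities $w$, $dw$, and $H^j w$ for $j \leq m$ have Lipschitz constants at most $\lambda_k^C$.

The probability that $|w(x)| + |dw(x)| \leq 2 \eta$ is at most $\lambda_k^C \eta^{d+1}$.
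We apply this on an $\eta \lambda_k^{-C}$-dense subset of $Y_k$ with at most $\lambda_k^C \eta^{-d}$ points.
If $\eta$ is a sufficiently negative power of $\lambda_k$, then with probability greater than $\frac12$,
\begin{equation}
\label{eq.first} |w| + |dw| \geq \eta \quad \text{on } Y_k.
\end{equation}

Next, for $j \geq 2$, induction shows that
\[
H^j w = 2 \, \partial^j w (H, \dots, H) + ( \text{terms involving only derivatives of $w$ of order less than $j$} ).
\]
For each vector $H \neq 0$, some homogeneous element of $\mc{J}$ of degree $j$ is nonzero at $H$.
On $\bar\U$, one can take $(t - \omega \cdot x)^j$ for a suitable unit vector $\omega$.
We integrate successively over the homogeneous parts of the jet, from degree $m$ down to degree $2$.
This shows that the event
\[
|dw(x)| \geq \eta / 4, \qquad |H^j w (x)| \leq 2 \eta' \quad (2 \leq j \leq m)
\]
has probability at most $\lambda_k^C (\eta')^{m-1}$.
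Now $m - 1 > d$.
So if $\eta' \leq \eta / 4$ is a sufficiently negative power of $\lambda_k$, then with probability greater than $\frac12$, this event occurs at no point of an $\eta' \lambda_k^{-C}$-dense subset of $Y_k$.

Fix an outcome with both properties.
By \eqref{eq.first}, at each point of $Y_k$ either $|w| \geq \eta / 2$ or $|dw| \geq \eta / 2$.
In the latter case, $|H^j w| \geq \eta'$ for some $j \leq m$.
Thus $S(w) \geq (\eta')^2$.
\end{proof}

\subsection{Nondegenerate Waves}

\begin{proposition} \label{prop.layer}
There are real moderate $v_k = u_k - e_k$ such that:
\begin{itemize}
\item $u_k$ and $e_k$ vanish on $\partial \U$, $u_k$ is supported in $G_{k+1} \cup \mc{C}$, and $e_k$ is negligible.
\item $\Box v_k$ is supported in $\mc{C}$.
\item $\mc{S}(v_k) \geq \lambda_k^{-C}$ on $\bar G_k \setminus \mc{C}$.
\end{itemize}
\end{proposition}

The proof uses the following algebraic fact.

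\begin{lemma} \label{lem.span}
There is $D \geq m$ with the following property.
For every null covector $\xi$, the $m$-jets at $0$ of the free waves $e^{i \xi(z)} P(z)$, with $P$ a polynomial of degree at most $D$, fill the complexification of the space $\mc{J}$ associated with $\bar\U$.
\end{lemma}

\begin{proof}
First allow all degrees.
A linear functional on $m$-jets has the form $q(\partial) |_{z = 0}$ for a polynomial $q$.
Suppose it annihilates the waves in question.
These include all derivatives of $e^{\zeta(z)}$ with respect to $\zeta$, along the complex null cone, at $\zeta = i \xi$.
Hence $q$ vanishes on this cone near $i \xi$.
Since $n \geq 2$, the symbol of $\Box$ is irreducible, so it divides $q$.
The functional therefore annihilates $\mc{J}$.
A finite $D$ suffices because $\dim \mc{J} < \infty$, and it does not depend on $\xi$ by Lorentz invariance.
\end{proof}

\subsubsection{Wave Packets}

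Fix $b \geq 1$, and let $\sigma := \lambda_k^{-b}$ and $\nu := \sigma^{-4}$.
Let $x = \kappa(s_x, y_x) \in \bar G_k$, with $|s_x| \leq s_0$ and $|y_x| \leq 1 - 1/k$, and let $|\alpha| \leq D$.
On a branch whose parameter range contains $s_x$, solve the transport equations
\[
\mc{T} a_0 = 0, \qquad \mc{T} a_{l+1} = -\Box a_l, \qquad \mc{T} := 2 \nabla^\sharp \theta + \Box \theta,
\]
with the following data on $s = s_x$:
\[
a_0 = \chi_0 \big( (y - y_x) / \sigma \big) (y - y_x)^\alpha, \qquad a_l = 0 \quad (l \geq 1).
\]
Here $\chi_0$ is supported in the unit ball and equals $1$ near $0$.
If there is a second branch, solve its transport equations with data at $s = 0$ equal to minus the values on the first branch.

All amplitudes are supported in $|y - y_x| \leq \sigma$, and $\| a_l \|_{C^j} \leq C_{l,j} \sigma^{-2l - j}$.
On the central ray $y = y_x$, the cutoff $\chi_0$ has no effect, so there the derivatives of order at most $j$ are bounded by $C_{l,j}$.
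These constants are uniform in $x$.
Let $l_k \to \infty$ so slowly that $C_{l,j} \leq \lambda_k$ for $l, j \leq l_k$.
Take $\chi$ equal to $1$ near $[-s_0, s_0]$ and to $0$ near $\pm 1$, and put
\[
u_{x, \alpha} := \sum_{\text{branches}} \chi(s) e^{i \nu \theta} \sum_{l \leq l_k} (i \nu)^{-l} a_l.
\]

This is moderate, vanishes on $\partial \U$, and is supported in $G_{k+1} \cup \mc{C}$.
Apart from terms supported in $\mc{C}$, the function $\Box u_{x, \alpha}$ equals $\sum \chi e^{i \nu \theta} (i \nu)^{-l_k} \Box a_{l_k}$, which is negligible.
Let $e_{x, \alpha}$ be the forward Dirichlet solution with this negligible source, and let $v_{x, \alpha} := u_{x, \alpha} - e_{x, \alpha}$.
Linear combinations of the real and imaginary parts of these packets, with coefficients of bounded absolute sum, have the first two properties in Proposition \ref{prop.layer}.

\subsubsection{The Boundary Layer}

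Take $b = 1$ and $x \in \bar G_k \cap \partial \U$, so that $s_x = 0$.
Let $\theta$ and $\tilde\theta$ be the two phases.
Their gradients differ, since one branch enters $\U$ toward the future and the other toward the past.
Hence $\N (\tilde\theta - \theta) \neq 0$.
In the sense of $m$-jets at $x$,
\[
(i \nu)^{-1} e^{-i \nu \theta} \, ( v_{x, \alpha} / \rho ) |_{\partial \U} = \N (\tilde\theta - \theta) \, (y - y_x)^\alpha + o(1),
\]
uniformly in $x$.
So the real and imaginary parts of $(v_{x, \alpha} / \rho) |_{\partial \U}$ satisfy the hypotheses of Lemma \ref{lem.generic} on $\partial \U$.
By the discussion after \eqref{eq.tangent}, we obtain a combination $v'_k$ of packets with $S(v'_k / \rho) \geq \lambda_k^{-C}$ on $\bar G_k \cap \partial \U$.

Any $x \in \bar G_k$ with $\rho(x)$ small lies within $C \rho(x)$ of $\bar G_k \cap \partial \U$.
Since $v'_k$ is moderate, there is $C_1 > 0$ such that
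\begin{equation}
\label{eq.layer} S(v'_k / \rho) \geq \lambda_k^{-C} \quad \text{on } \bar G_k \cap \{ \rho \leq \lambda_k^{-C_1} \}.
\end{equation}
If there are no reflected beams, this set is empty, and we take $v'_k = 0$.

\subsubsection{The Interior}

Now take $b = C_1 + 1$ and $x \in Y_k := (\bar G_k \setminus \mc{C}) \cap \{ \rho \geq \lambda_k^{-C_1} \}$.
Suppose $x$ is also a point $\kappa(s, y)$ of the second branch.
Comparing the times of $\kappa(0, y)$ and $\kappa(0, y_x)$ gives
\[
|y - y_x| \gtrsim |s_x| \gtrsim \rho(x) \gg \sigma.
\]
So only the first branch contributes to $u_{x, \alpha}$ near $x$.

By induction, $a_l$ vanishes at $x$ to order $|\alpha| - l$ for $l \leq |\alpha|$.
Let $p_l$ be its homogeneous Taylor part of that degree.
With $L := \nabla^\sharp \theta (x)$, the transport equations give
\[
p_0 (z) = ( dy |_x (z) )^\alpha, \qquad L p_0 = 0, \qquad 2 L p_{l+1} = -\Box p_l.
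\]
Consequently, in the sense of $m$-jets at $z = 0$ and uniformly in $x$,
\[
\nu^{|\alpha|} e^{-i \nu \theta(x)} v_{x, \alpha} (x + z / \nu) = e^{i \, d\theta |_x (z)} P_\alpha (z) + o(1), \qquad P_\alpha := \sum_{l \leq |\alpha|} i^{-l} p_l.
\]

The $P_\alpha$ solve $2 i L P + \Box P = 0$, which says that $e^{i \, d\theta |_x (z)} P(z)$ is a free wave.
The top degree part of any polynomial solution is annihilated by $L$, so it is a polynomial in $dy |_x (z)$.
By induction on the degree, the $P_\alpha$ span all polynomial solutions of degree at most $D$.
Lemma \ref{lem.span} and compactness now show that the real and imaginary parts of the packets satisfy the hypotheses of Lemma \ref{lem.generic} on $Y_k$.
Note that their jets do lie in $\mc{J}$, since they are free waves outside $\mc{C}$.

Apply that lemma with $w_k = v'_k$, and let $v_k := v'_k + z_k$.
Then $S(v_k) \geq \lambda_k^{-C}$ on $Y_k$.
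If $B$ is large, then \eqref{eq.layer} persists for $v_k$.
This proves Proposition \ref{prop.layer}. \qed

\subsection{Proof of Theorem \ref{thm.fill}}

From now on, all sets and functions are restricted to $\M_{I'}$.

\subsubsection{Truncation}

By the network property and compactness, $\mc{C} \subseteq G_{k-1}$ for large $k$.
Hence $\bar G_{k-1}$ lies at distance $\gtrsim k^{-2}$ from the complement of $G_k$.
Choose moderate $\chi_k$, equal to $1$ near $\bar G_{k-1}$ and supported in $G_k$.
Let $R_k := \supp d\chi_k \subseteq G_k \setminus \bar G_{k-1}$.

We modify multiplication by $\chi_k$ so that its error vanishes to third order on $\partial \U$.
By \eqref{eq.rho},
\[
F \in \rho^j C^\infty \quad \Longrightarrow \quad F - \frac{\Box (\rho^2 F)}{(j+1)(j+2)} \in \rho^{j+1} C^\infty.
\]
Start with $F = [\Box, \chi_k] v$, and apply this for $j = 0, 1, 2$.
We obtain a differential operator $\Theta_k$, of fixed order and with moderate coefficients, such that
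\[
\Theta_k v - \chi_k v \in \rho^2 C^\infty, \qquad \Box \Theta_k v - \chi_k \Box v \in \rho^3 C^\infty.
\]
Both differences are supported in $R_k$.

\subsubsection{Summation}

In the following sums, $k$ and $l$ are even.
With $A$ and then an even $k_0$ to be taken large, let
\[
\phi := \Theta_{k_0} z + \sum_{k \geq k_0} \varepsilon_k \Theta_{k+2} v_k, \qquad \varepsilon_k := 2^{-A k^2},
\]
where $z$ is a smooth free Dirichlet wave chosen below.
The series converges in $C^\infty$.
Its sum vanishes on $\partial \U$ and is supported in the union of the beams.
Moreover,
\[
\Box \phi = F_\ast + \sum_{k \geq k_0} F_k,
\]
where $F_\ast := \sum_k \varepsilon_k \Box v_k$ is supported in $\mc{C}$, and where $F_k \in \rho^3 C^\infty$ is the truncation error supported in $R_k$.
In particular, $\Box \phi = 0$ on $\partial \U$.

For $k > k_0$, the function $u_{k-2}$ vanishes near $R_k$.
Thus, near $R_k$,
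\begin{equation}
\label{eq.shell} \frac{\phi}{\varepsilon_k} = v_k - \frac{\varepsilon_{k-2}}{\varepsilon_k} \Theta_k e_{k-2} + \sum_{l > k} \frac{\varepsilon_l}{\varepsilon_k} v_l.
\end{equation}
Since $\varepsilon_{k-2} / \varepsilon_k \leq \lambda_k^{4A}$, the middle term is negligible, and so is $F_k / \varepsilon_k$.
Since $\varepsilon_l / \varepsilon_k \leq \lambda_l^{-A (l - k)}$, the last term is moderate.
For large $A$, its $C^{m+1}$-norm is $O(\lambda_k^{C - A})$, with $C$ independent of $A$.
By Proposition \ref{prop.layer}, we can fix $A$ and $k_0$ so that
\begin{equation}
\label{eq.lower} \mc{S}(\phi / \varepsilon_k) \geq \lambda_k^{-C} \quad \text{on } R_k, \qquad k \geq k_0.
\end{equation}
For $k = k_0$, the middle term of \eqref{eq.shell} is replaced by $\Theta_{k_0} z / \varepsilon_{k_0}$, so here we require $z$ to be small.

It remains to choose $z$.
Let $Y$ consist of $\mc{C}$ and one point of $G_{k_0 - 1} \cap \U$.
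This is a compact subset of $\U$ near which $\Theta_{k_0} z = z$.
Every element of $\mc{J}$ is the $m$-jet, at any given point of $Y$, of a smooth free Dirichlet wave, obtained by cutting off the Cauchy data of the polynomial.
So Lemma \ref{lem.generic}, applied to constant sequences, provides arbitrarily small $z$ with $S(\phi) > 0$ on $Y$.
In particular, $\phi \not\equiv 0$.

\subsubsection{The Potential}

Apply Lemma \ref{lem.repair} to $(\phi, F_\ast)$ and to each pair $(\phi / \varepsilon_k, F_k / \varepsilon_k)$.
Since \eqref{eq.repair} is homogeneous in $(\phi, F)$, we obtain
\[
F_\ast = a_\ast \phi - 2 H_\phi c_\ast, \qquad F_k = a_k \phi - 2 H_\phi c_k.
\]
The sequences $a_k$ and $c_k$ are negligible, by \eqref{eq.shell}, \eqref{eq.lower}, and the fact that $\Box \phi = F_k$ near $R_k$.
Hence $a := a_\ast + \sum a_k$ and $c := c_\ast + \sum c_k$ are smooth, and $\Box \phi + 2 H_\phi c = a \phi$.
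Therefore
\[
\Box (e^c \phi) = [ a + \Box c + g ( \nabla^\sharp c, \nabla^\sharp c ) ] \, e^c \phi,
\]
and $e^c \phi$ is the required wave. \qed

\section{Consequences and Applications} \label{sec.app}

\subsection{The Characterizations}

We first note that a hidden web contains no point of $\Gamma$ at which $\partial \U$ is strictly null convex.
Indeed, $-\rho$ would have a maximum there, and (W1) would fail.

\begin{proof}[Proof of Theorem \ref{thm.iff}]
By this observation, a web hidden from a pair as in (2) misses $\Lambda \cup \Lambda'$.
So (1) implies (2) by Theorem \ref{thm.obs}.
Clearly, (2) implies (3).

Suppose a web $K$ misses $\Lambda \cup \Lambda'$.
The fixed convex points form an open subset of $\partial \U$.
So the restriction of $K$ to a slightly larger interval than $I_0$ is a web satisfying (A).
Theorem \ref{thm.wave} gives a nonzero wave on some $\M_{I'}$, with $I_0$ in the interior of $I'$, that vanishes near $\Lambda \cup \Lambda'$.
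Extend $V$ smoothly, and continue the wave to $\M_I$ by solving the Dirichlet problem.
This contradicts (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.static}]
Assume (1), and add a constant so that $\psi_0 > 0$.
For small $\varepsilon$, the function $\psi_0 - \varepsilon t^2$ is strictly null convex outside $\R \times \W_0$.
For large $T$, it is negative at $t = \pm T$.
Its maximum on a hidden web would violate Definition \ref{def.web}.
So (2) holds by Theorem \ref{thm.obs}, and (3) follows from (2).

Assume (3), and fix $\Gamma_0, \W_0$.
Apply Lemma \ref{lem.hull} with $J = \R$ to $\R \times \Gamma_0$ and $\R \times \W_0$.
By translation invariance, the zero set has the form $\R \times K_0$.
Suppose $K_0 \neq \emptyset$.
Then $I \times K_0$ is a web satisfying (B) for every $I$, and $K_0$ misses $\Lambda \cup \Lambda'$.
By Theorem \ref{thm.wave}, neighborhoods of $\Lambda$ and $\Lambda'$ whose closures miss $K_0$ fail to detect for every $T$.
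This contradicts (3).

Thus $K_0 = \emptyset$, and some $\psi \in \mc{P}$ is positive at $t = 0$.
Let $\psi_1 (x) := \int \psi(t, x)^2 dt$.
For $x \notin \W_0$, $|\omega| = 1$, and $L_\pm := (1, \pm \omega)$,
\[
\nabla^2 \psi_1 (\omega, \omega) = \frac12 \sum_\pm \int \nabla^2 (\psi^2) (L_\pm, L_\pm) \, dt \geq \sum_\pm \int (L_\pm \psi)^2 dt \geq 2 \int (\partial_t \psi)^2 dt > 0.
\]
Also, $\N \psi_1 \leq 0$ outside $\Gamma_0$.
So $\psi_0 := \psi_1 + \varepsilon \rho(0, \cdot)$ satisfies (1) for small $\varepsilon > 0$.

Finally, let $\Omega$ be the unit ball and $\Lambda' = \emptyset$.
If $\Lambda$ contains the hemisphere $\{ \omega \cdot x \geq 0 \}$, then $\omega \cdot x + \varepsilon |x|^2$ satisfies (1) for small $\varepsilon > 0$.
Otherwise, by the separation theorem, $0$ is a convex combination $\sum \alpha_i x_i$ of points $x_i \in \partial \Omega \setminus \Lambda$.
Any convex $\psi_0$ then satisfies
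\[
\textstyle \sum \alpha_i \N \psi_0 (x_i) = \sum \alpha_i \, x_i \cdot \nabla \psi_0 (x_i) \geq \sum \alpha_i \, x_i \cdot \nabla \psi_0 (0) = 0.
\]
So (1) fails when $\Gamma_0$ omits the points $x_i$.
\end{proof}

\subsection{The Null Cone Region}

\begin{proof}[Proof of Corollary \ref{cor.shao}]
Write $f = f_P$.
Then $\nabla^2 f = g / 2$ vanishes on null vectors.
Also, $f < 0$ on the ends by \eqref{eq.shao}, and $f \geq 0$ at $t = t_0$.

Let $P \notin \bar\U$, and suppose $K$ is hidden from $(\Gamma_\dagger, \emptyset)$.
Then $\max_K f > 0$.
For small $\varepsilon > 0$, the strictly null convex function $f + \varepsilon h$ attains its maximum on $K$ at a point where $f > 0$.
This point must lie in $\partial \U \setminus \Gamma_\dagger$ and satisfy $\N f \geq \varepsilon$, which is impossible.
So $\Gamma_\dagger$ has a weight $\psi$.
The same function is a weight for every neighborhood of the compact set $\{ \N \psi \geq 0 \} \subseteq \Gamma_\dagger$.
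This proves the second assertion.

Now let $P$ be arbitrary, let $\Gamma \supseteq \bar\Gamma_\dagger$ be open, and let $Z := (\partial \U \cap \M_I) \setminus \Gamma$.
We claim that
\begin{equation}
\label{eq.Nf} \N f \leq C \max (-f, 0) \quad \text{on } Z.
\end{equation}
It suffices to check this near each $q \in Z$ with $f(q) = 0$.
Near such a point, $\N f \leq 0$ on the closure $Z_+$ of $\partial \U \cap \{ f > 0 \}$.
\begin{itemize}
\item If $q \neq P$, then $\nabla^\sharp f$ is null at $q$, so $f |_{\partial \U}$ is not critical there.
Hence $\dist (x, Z_+) \lesssim \max (-f(x), 0)$, which gives \eqref{eq.Nf}.
\item If $q = P$, let $r := |x - P|$.
On $\partial \U$, we have $\N f = O(r^2)$ and $d(\N f) = O(r)$, while $f$ has a nondegenerate critical point at $P$.
If $f(x) < 0$, then either $|f(x)| \gtrsim r^2$ or $\dist (x, Z_+) \lesssim |f(x)| / r$.
Each case gives \eqref{eq.Nf}.
\end{itemize}

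Fix $\mu > C$, and suppose $K$ is hidden from $(\Gamma, \emptyset)$.
The maximum of $f + \varepsilon e^{\mu h}$ on $K$ is positive, and for small $\varepsilon$ it is not attained on the ends.
By strict null convexity, it is attained at a point of $Z$ where $\N f \geq \varepsilon \mu e^{\mu h}$.
Since $-f < \varepsilon e^{\mu h}$ there, this contradicts \eqref{eq.Nf}.
Theorem \ref{thm.obs} completes the proof.
\end{proof}

\subsection{The Optimal Time}

\begin{proof}[Proof of Corollary \ref{cor.time}]
Let $T := \tau_+ - \tau_-$.
If $T > T_\ast$, then \eqref{eq.shao} holds for some $P$, and Corollary \ref{cor.shao} applies.

Suppose $T < T_\ast$.
Following a timelike curve in $\U$, we find $a_\pm \in \Omega_{\tau_\pm}$ with $|a_+ - a_-| < T$.
For $0 \leq \vartheta \leq 1$, let
\[
E_\pm^\vartheta := a_\pm + \vartheta ( \bar\Omega_{\tau_\pm} - a_\pm ), \qquad R_\pm^\vartheta (x) := \max_{y \in E_\pm^\vartheta} |y - x|.
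\]
The quantity $\min ( R_+^\vartheta + R_-^\vartheta )$ is continuous in $\vartheta$.
It is less than $T$ at $\vartheta = 0$ and greater than $T$ at $\vartheta = 1$.
Fix $\vartheta \in (0, 1)$ where it equals $T$.
Let $x_0$ be a minimizer, and let $P := ( \tau_- + R_-^\vartheta (x_0), x_0 )$.

Zero is a subgradient of $R_+^\vartheta + R_-^\vartheta$ at $x_0$.
Hence there are finitely many points $y_i^\pm \in E_\pm^\vartheta$ farthest from $x_0$, in unit directions $\omega_i^\pm$, and weights $\alpha_i^\pm > 0$, such that
\[
\sum_i \alpha_i^+ = \sum_i \alpha_i^- = 1, \qquad \sum_i \alpha_i^+ \omega_i^+ + \sum_i \alpha_i^- \omega_i^- = 0.
\]
The segments from $P$ to $(\tau_\pm, y_i^\pm)$ have the null directions $(\pm 1, \omega_i^\pm)$, and these directions balance.
In particular, $P$ lies in the convex hull of the endpoints.
The endpoints lie in $\U$ because $\vartheta < 1$, so by convexity the segments lie in $\U$ as well.

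Prolong the segments slightly beyond $t = \tau_\pm$.
By Example \ref{ex.graph}, they form a null web over an interval containing $I$ in its interior.
This web does not meet $\partial \U$, so Theorem \ref{thm.wave}, with $I' = I$, gives the required wave.
\end{proof}

\end{document}
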